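\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
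\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fc}{\mathfrak c}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Ergodic steady Euler flows]{Existence of ergodic steady Euler flows\\ in Euclidean domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct steady solutions to the incompressible Euler equation in bounded domains of $\RR^3$ whose flow is Bernoulli with respect to the volume and has a positive Lyapunov exponent almost everywhere. In particular, almost every stream line is dense. The solutions are analytic Beltrami fields, and the domain can be a solid torus of any knot type. If one allows four boundary components, the result holds for an open set of domains. The question of whether a stream line of a steady flow can fill a three-dimensional region goes back to Arnold and H\'enon, and that of positive metric entropy was posed by Berger, Florio and Peralta-Salas.
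\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\label{S.intro}

The velocity field $u$ of an ideal fluid in equilibrium in a bounded domain $\Om\subset\RR^3$ solves the steady Euler equation
\[
(u\cdot\nabla)u=-\nabla P\,,\qquad \Div u=0\,,
\]
and is tangent to $\pd\Om$. The fluid particles travel along the integral curves of $u$, or {\em stream lines}, and their motion defines a volume-preserving flow on $\overline\Om$.

This flow has the first integral $P+\frac12|u|^2$. When that function is constant and $u$ does not vanish, one has $\curl u=\la u$ for a function $\la$, which is again a first integral. Hence, as Arnold and H\'enon observed~\cite{Ar65,Ar66,He66}, complicated stream lines should be sought among the solutions of
\begin{equation}\label{Beltrami}
\curl u=\la u\,,\qquad \Div u=0
\end{equation}
with $\la$ constant. These are called {\em Beltrami fields}, and all of them solve the steady Euler equation. Those with $\la=0$ that are tangent to the boundary are the {\em harmonic fields}\/ of the domain.

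Arnold expected the stream lines of Beltrami fields to be as complicated as the orbits of celestial mechanics. H\'enon's numerical experiments on the ABC flows~\cite{He66} led him to suggest that a single stream line can densely fill a three-dimensional region~\cite[Appendix~2]{Ar89}. Such regions are routinely seen in simulations~\cite{Dombre}. A precise form of the question appears as an open problem in the work of Berger, Florio and Peralta-Salas~\cite[Section~2]{BFP}. They ask for a Euclidean Beltrami field with positive metric entropy, that is, with a bounded invariant set of positive volume whose points have a positive Lyapunov exponent.

A good deal is known about the stream lines of Euclidean Beltrami fields. Enciso and Peralta-Salas showed that they can form periodic orbits and invariant tori of any link type~\cite{Annals,Acta}. Horseshoes were found in~\cite{EPR}, and it is proved in~\cite{BFP} that any area-preserving map of the disk can be approximated by rescaled return maps of a Beltrami field. The chaotic sets provided by these results are not shown to have positive volume. Ergodic steady flows do exist if one changes the setting. On curved $3$-manifolds there are Anosov Beltrami fields~\cite{AK,EKP}, and convex integration yields H\"older continuous weak solutions with a flow conjugate to a prescribed one~\cite{EPP}. As far as we know, however, no smooth steady flow in a Euclidean domain was known to have positive metric entropy, or even a stream line whose closure has interior points.

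In this paper we show that both things can happen, and that the chaotic region can be the whole domain. Recall that a flow preserving a probability measure is {\em Bernoulli}\/ if each of its time-$t$ maps, $t\neq0$, is measurably isomorphic to a Bernoulli shift. Throughout, smooth means $C^\infty$, up to the boundary if there is one.

\begin{theorem}\label{T.main}
Let $\ga$ be a smoothly embedded closed curve in $\RR^3$ and let $\cU$ be a neighborhood of $\ga$. For every real $\la$ with $|\la|$ small enough, there are a solid torus $\Om\subset\cU$ with analytic boundary, isotopic to a tubular neighborhood of $\ga$, and a nonvanishing analytic solution $u$ of~\eqref{Beltrami} in a neighborhood of $\overline\Om$, tangent to $\pd\Om$, such that:
\begin{enumerate}
\item[(i)] The flow of $u$ is Bernoulli with respect to the normalized volume of $\Om$. In particular, it is ergodic and mixing, and almost every stream line is dense in~$\Om$.
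\item[(ii)] There is a constant $\chi>0$ such that the Lyapunov exponents of almost every point of $\Om$ are $\chi$, $0$ and $-\chi$. The metric entropy of the flow is $\chi$.
\end{enumerate}
\end{theorem}

After a dilation one obtains examples of every knot type for any prescribed $\la\in\RR$. The solid tori in Theorem~\ref{T.main} are found by adjusting fifteen parameters. No adjustment is needed if the domain has three tunnels, and then the phenomenon is stable:

\begin{theorem}\label{T.stable}
Let $\ga$ and $\cU$ be as above. There are $\de>0$ and a domain $\Om_0\subset\cU$ with analytic boundary, obtained by removing three disjoint solid tori from a solid torus isotopic to a tubular neighborhood of $\ga$, with the following property. If $\Psi:\overline{\Om_0}\to\RR^3$ is a smooth embedding and
\[
\|\Psi-\id\|_{C^5}+|\la|<\de\,,
\]
then $\Om:=\Psi(\Om_0)$ carries a smooth nonvanishing solution $u$ of~\eqref{Beltrami} that is tangent to the boundary and satisfies {\rm(i)} and {\rm(ii)}. Moreover, {\rm(i)} and {\rm(ii)} hold for every smooth divergence-free field tangent to $\pd\Om$ that is close enough to $u$ in $C^2(\overline\Om)$.
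\end{theorem}

Let us be precise about the scope of these results. They show that stream lines can fill a region in a bounded analytic domain, which is the setting of Arnold's structure theorem~\cite{Ar65}. They also solve the problem in~\cite{BFP} for Beltrami fields on open subsets of Euclidean space, the invariant set being $\overline\Om$. We do not obtain a field with positive metric entropy defined on all of $\RR^3$, and we say nothing about the ABC flows or about rates of mixing. The approximation theorem of~\cite{Acta} gives global Beltrami fields close to the field of Theorem~\ref{T.main}, but they need not have an invariant torus near $\pd\Om$, and our proof requires one.

The plan of the paper is the following. Section~\ref{S.strategy} describes the proof and the origin of its ingredients. Thin tubes of variable section are introduced in Section~\ref{S.tubes}, and their harmonic and Beltrami fields are studied in Sections~\ref{S.harmonic} and~\ref{S.Beltrami}. In Section~\ref{S.approx} we show how to prescribe the dynamics of these fields, up to a small error, through the shape of the tube. Section~\ref{S.model} presents the dynamics that we prescribe and Section~\ref{S.Bernoulli} gives a criterion for the Bernoulli property. Both theorems are proved in Section~\ref{S.main}. Section~\ref{S.remarks} contains a short application to the set of nearby steady flows.

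\section{Strategy of the proof and outline of the paper}
\label{S.strategy}

We start from the idea that Enciso and Peralta-Salas used in~\cite{Acta} to construct knotted vortex tubes. They solve a boundary value problem for the curl operator in a thin tube, which makes the boundary exactly invariant. For small $\la$ the solution is close to the harmonic field, whose Poincar\'e map can be computed asymptotically in the thickness, and they apply a persistence theorem to this map. Their tubes have circular sections, so the Poincar\'e map is close to a rotation and the persistence theorem is of KAM type. We let the section vary along the tube and use the same scheme to reach hyperbolic dynamics. The proof has three stages.

\vspace{2ex}

\noindent{\bf Stage 1: Fields in a tube of variable section.}
Consider a tube of thickness $\ep$ whose rescaled sections form a loop of planar domains $D_s$. We prove that, as $\ep\to0$, the Poincar\'e map of a harmonic field converges to the displacement of a two-dimensional irrotational fluid that fills the moving container $D_s$ (Theorem~\ref{T.harmonic}). We also compute the return time to first order. Beltrami fields with small $\la$ in nearby domains are small perturbations of this field (Proposition~\ref{P.Beltrami}).

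\vspace{2ex}

\noindent{\bf Stage 2: Prescribing the Poincar\'e map.}
When the container recovers its shape, the fluid particles need not recover their positions. We show that their displacement can be made arbitrarily close to the restriction of any Hamiltonian diffeomorphism that preserves the container (Theorem~\ref{T.approx}). The reason is that the Lie brackets of gradients of harmonic polynomials span all the polynomial divergence-free fields of the plane. This is the main new point. Unlike in~\cite{BFP}, we approximate the first return map to a global section, and the boundary of the section stays invariant.

Brackets are realized through fast oscillations, a standard device in control theory~\cite{KJ}. Related controllability results for diffeomorphisms and for potential flows can be found in~\cite{AC,GH}. The dependence on the domain of the dynamics of a harmonic field on the boundary has been studied by Roussel~\cite{Roussel}.

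\vspace{2ex}

\noindent{\bf Stage 3: Persistence of ergodicity.}
Approximating an ergodic map is of no use unless its ergodicity survives the error. Here the invariance of the boundary is decisive. Arroyo and Pujals~\cite{AP} discovered that blown-up pseudo-Anosov maps are $C^2$-robustly transitive on surfaces with boundary. Berger and Turaev~\cite{BT}, building also on~\cite{Przytycki}, showed that an area-preserving version keeps positive metric entropy as long as its boundary curves persist. Our model for Theorem~\ref{T.stable} is essentially theirs. For Theorem~\ref{T.main} we replace three boundary circles by degenerate fixed points, using Katok's slow-down~\cite{Katok}. In the spirit of Gerber's conditional stability theorem~\cite{Gerber}, the hyperbolicity then persists if the $1$-jets at these points are preserved. We enforce this with Brouwer's theorem.

Ergodicity is deduced from an invariant cone field, following Wojtkowski~\cite{Wojtkowski} and Katok and Burns~\cite{KB}. To get weak mixing of the flow we use a second-order invariant of the return time at a hyperbolic fixed point. It is a version of the cocycle in~\cite{FH}, and the way we use it is close to~\cite{FMT}. The curvature of $\ga$ allows us to make it nonzero.

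\section{Geometry of thin tubes of variable section}
\label{S.tubes}

Parametrize $\ga$ by arc length $s$ and call $\ell$ its length. For $s\in\RR$, let $e_1(s),e_2(s)$ be normal vectors such that $(\ga',e_1,e_2)$ is a positive orthonormal frame and
\[
e_j'=-\ka_j\,\ga'\,.
\]
The norm of $\ka:=(\ka_1,\ka_2)$ is the curvature of $\ga$, which is not identically zero. This parallel frame need not be periodic, but there is a rotation $\cR$ of $\RR^2$ such that
\[
x_\ep(s,y):=\ga(s)+\ep\, y_1e_1(s)+\ep\, y_2e_2(s)
\]
satisfies $x_\ep(s+\ell,y)=x_\ep(s,\cR y)$. Thus $x_\ep$ is defined on the flat manifold
\[
N:=(\RR\times\RR^2)\big/\big((s+\ell,y)\sim(s,\cR y)\big)\,,
\]
and it embeds any given compact subset of $N$ when $\ep$ is small. The Euclidean metric and volume become
\begin{equation}\label{metric}
B^2ds^2+\ep^2|dy|^2\,,\qquad \ep^2B\,ds\,dy\,,\qquad\text{with } B:=1-\ep\,\ka(s)\cdot y\,.
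\end{equation}

Let $D\subset\RR^2$ be a compact connected domain with smooth boundary.

\begin{definition}
A {\em profile}\/ based at $D$ is a family $D_s=\Theta_s(D)$, $0\leq s\leq\ell$, where $\Theta_s:D\to\RR^2$ is a smooth path of embeddings, such that $D_s=D$ for $s$ near $0$ and $D_s=\cR^{-1}D$ for $s$ near $\ell$.
\end{definition}

A profile determines a compact manifold with boundary $M:=\{(s,y):y\in D_s\}\subset N$ and, for small $\ep$, a tube $\cT_\ep:=x_\ep(M)$. We identify $\cT_\ep$ with $M$, and $D$ with the section $\{s=0\}$. If $D$ is a disk, $M$ is a disk bundle inside the normal bundle $N$. Translating a section of this disk bundle to $y=0$ and shrinking the fibers, one sees that $\cT_\ep$ is isotopic to a tubular neighborhood of $\ga$.

Let $|D_s|$ be the area of $D_s$, $\nu$ its outer normal and $v_s$ the normal velocity of $\pd D_s$. A field $V=(V^s,V^y)$ is tangent to $\pd M$ if and only if $V^y\cdot\nu=V^sv_s$ there. For any smooth function $F$ on $M$,
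\begin{equation}\label{Reynolds}
\frac d{ds}\int_{D_s}F\,dy=\int_{D_s}\pd_sF\,dy+\int_{\pd D_s}Fv_s\,.
\end{equation}
In particular, the Neumann problem
\begin{equation}\label{Neumann}
\De_yq_s=\frac d{ds}\log|D_s|\quad\text{in }D_s\,,\qquad \pd_\nu q_s=v_s\quad\text{on }\pd D_s
\end{equation}
has a solution, unique up to a constant, and $\pd_s+\nabla_yq_s$ is tangent to $\pd M$. The {\em transport}\/ of the profile is the family of diffeomorphisms $\Phi_s:D\to D_s$ given by
\[
\pd_s\Phi_s=\nabla_yq_s\circ\Phi_s\,,\qquad\Phi_0=\id\,.
\]

A smooth field $X$ on $M$ that is tangent to the boundary and has $X^s>0$ defines a Poincar\'e map $\Pi_X:D\to D$ and a return time $r_X:D\to(0,\infty)$. Both depend continuously on $X$ in the $C^2$ topology. If $X$ preserves a smooth volume form, then $\Pi_X$ preserves the area form on $D$ given by the flux of $X$, and the flow of $X$ is isomorphic to the special flow over $\Pi_X$ with roof function $r_X$.

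We will also consider profiles and isotopies that depend smoothly on a parameter $m$ in a closed Euclidean ball. In that case, the conditions imposed for $s$ near $0$ and $\ell$ are understood to hold on intervals independent of $m$.

\section{Harmonic fields in thin tubes of variable section}
\label{S.harmonic}

In this section we show that the transport of a profile governs the dynamics of a harmonic field of the tube.

\begin{theorem}\label{T.harmonic}
Fix a profile with transport $\Phi_s$, and set
\begin{equation}\label{varrho}
\varrho(y):=-2\int_0^\ell|D_s|\,\ka(s)\cdot\Phi_s(y)\,ds\,.
\end{equation}
For small $\ep$ there are a harmonic field $h$ of $\cT_\ep$ with $h^s>0$ and a constant $T_\ep$ such that
\[
\|\Pi_h-\cR\Phi_\ell\|_{C^2(D)}+\Big\|\frac{r_h-T_\ep}\ep-\varrho\Big\|_{C^2(D)}\leq C\ep\,.
\]
If the profile depends smoothly on $m$, the constant $C$ and the range of $\ep$ can be taken independent of $m$.
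\end{theorem}

\begin{proof}
Let $\be$ be a closed $1$-form on $M$. By~\eqref{metric}, its dual vector field is $B^{-1}\cA\be$, where
\[
\cA:=\operatorname{diag}(B^{-1},\ep^{-2}B,\ep^{-2}B)\,.
\]
This field is harmonic if and only if $V:=\cA\be$ is tangent to $\pd M$ and satisfies $\pd_sV^s+\Div_yV^y=0$. Let us call a field $V$ with these two properties {\em balanced}. We first construct a formal solution and then correct a truncation of it.

Consider the series
\[
\be=\sum_{j\geq0}\ep^j\big(b_j(s)\,ds+\ep^2d\psi_j\big)\,,
\]
with $b_j$ periodic and $\psi_j\in C^\infty(M)$. Then $\cA\be=\sum_j\ep^jV_j$, where
\[
V_j=(b_j+P_j,\ \nabla_y\psi_j+\tilde P_j)\,.
\]
Here $P_j$ and $\tilde P_j$ are smooth, depend only on the $b_i,\psi_i$ with $i<j$, and vanish for $j=0$. Proceeding by induction, choose $b_j$ so that $\int_{D_s}(b_j+P_j)\,dy$ equals $1$ if $j=0$ and $0$ otherwise. The field $V_j$ is balanced if and only if, for each $s$,
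\begin{align*}
\De_y\psi_j&=-\pd_s(b_j+P_j)-\Div_y\tilde P_j&&\text{in }D_s\,,\\
\pd_\nu\psi_j&=(b_j+P_j)\,v_s-\tilde P_j\cdot\nu&&\text{on }\pd D_s\,.
\end{align*}
By~\eqref{Reynolds}, the compatibility condition for this problem is that $\int_{D_s}(b_j+P_j)\,dy$ be independent of $s$, which holds. The solution with zero mean on each section is a smooth function on $M$, and this completes the induction. Comparing the case $j=0$ with~\eqref{Neumann}, we get
\begin{equation}\label{order0}
b_0=|D_s|^{-1}\,,\qquad\nabla_y\psi_0=b_0\nabla_yq_s\,.
\end{equation}

Let $\hat\be$ be the sum of the terms with $j\leq7$. Then $\cA\hat\be=\sum_{j\leq7}\ep^jV_j+\ep^8W$, where $W$ is bounded in every $C^k(M)$ uniformly in $\ep$. The field $\cA(\hat\be+dw)$ is balanced if $w$ is the zero mean solution of the Neumann problem
\begin{equation}\label{weak}
\int_M\cA\nabla w\cdot\nabla\phi\,ds\,dy=-\ep^8\int_MW\cdot\nabla\phi\,ds\,dy\qquad\text{for all }\phi\in H^1(M)\,,
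\end{equation}
where $\nabla=(\pd_s,\nabla_y)$. Since $\cA\geq\frac12$, the choice $\phi=w$ and the Poincar\'e inequality of the fixed manifold $M$ give $\|w\|_{L^2(M)}\leq C\ep^8$.

To bound derivatives, use the variable $\tilde s:=s/\ep$. Problem~\eqref{weak} becomes
\[
\pd_{\tilde s}(B^{-1}\pd_{\tilde s}w)+\Div_y(B\nabla_yw)=-\pd_{\tilde s}(\ep^9W^s)-\Div_y(\ep^{10}W^y)\,,
\]
and the conormal derivative of $w$ is the normal component of $-(\ep^9W^s,\ep^{10}W^y)$. On the slabs $|\tilde s-\tilde s_0|\leq2$ this problem is uniformly elliptic, and its coefficients and lateral boundary are smooth uniformly in $\ep$ and $\tilde s_0$. The $L^2(d\tilde s\,dy)$ norm of $w$ on a slab is at most $C\ep^{15/2}$. Hence the local elliptic estimates bound the $C^3$ norm of $w$ in the variables $(\tilde s,y)$ by $C\ep^{15/2}$. Going back to $s$, we obtain $\|w\|_{C^3(M)}\leq C\ep^{9/2}$, so $\|\cA\,dw\|_{C^2(M)}\leq C\ep^2$.

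The harmonic field $h:=B^{-1}\cA(\hat\be+dw)$ therefore satisfies
\[
h^s=b_0+\ep\,(b_1+2b_0\,\ka\cdot y)+O(\ep^2)\,,\qquad h^y=\nabla_y\psi_0+O(\ep)
\]
in $C^2(M)$. In particular $h^s>0$. By~\eqref{order0}, its trajectories solve $dy/ds=\nabla_yq_s+O(\ep)$. Gronwall's inequality shows that the one starting at $(0,y_0)$ is $y(s)=\Phi_s(y_0)+O(\ep)$, with the error measured in $C^2$ with respect to $y_0$. This gives the estimate for $\Pi_h$. Finally,
\[
r_h(y_0)=\int_0^\ell\frac{ds}{h^s(s,y(s))}=\int_0^\ell\frac{b_0-\ep b_1}{b_0^2}\,ds-2\ep\int_0^\ell\frac{\ka\cdot\Phi_s(y_0)}{b_0}\,ds+O(\ep^2)
\]
in $C^2(D)$, and we call $T_\ep$ the first integral on the right. All the bounds we have used are uniform on compact smooth families of profiles.
\end{proof}

\section{Beltrami fields in nearby domains}
\label{S.Beltrami}

Let $\Om\subset\RR^3$ be a smooth bounded domain. We use the following standard facts~\cite{FT,ABDG}. The harmonic fields of $\Om$ form a space $\cH$ of smooth fields whose dimension is the first Betti number of $\Om$. Call $\cP$ the $L^2$ projection onto $\cH$. If $F\in H^k(\Om)$ is divergence-free and has zero flux through each component of $\pd\Om$, there is a unique field $KF$, tangent to the boundary, such that
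\[
\curl KF=F\,,\qquad\Div KF=0\,,\qquad\cP KF=0\,,
\]
and $\|KF\|_{H^{k+1}}\leq C_k\|F\|_{H^k}$ for all $k\geq0$.

Beltrami fields with prescribed harmonic part were constructed in~\cite[Section~6]{Acta}. We need a variant in which the domain moves too. No uniformity in the thickness is required, as $\ep$ will be fixed before $\la$.

\begin{proposition}\label{P.Beltrami}
Let $h\in\cH$. If $\Psi:\overline\Om\to\RR^3$ is a smooth embedding and $\|\Psi-\id\|_{C^5}+|\la|$ is small enough, there is a unique smooth solution $u$ of~\eqref{Beltrami} in $\Psi(\overline\Om)$, tangent to the boundary, such that
\[
V:=(\det D\Psi)\,\Psi^*u
\]
satisfies $\cP V=h$. The pulled back field $\Psi^*u\in C^2(\overline\Om)$ depends continuously on $(\Psi,\la)\in C^5\times\RR$, and it equals $h$ at $(\id,0)$.
\end{proposition}

\begin{proof}
The field $u$ is divergence-free and tangent to the boundary if and only if $V$ is. The equation $\curl u=\la u$ is equivalent to $\curl(GV)=\la V$, where $G:=D\Psi^TD\Psi/\det D\Psi$. A curl has zero flux through any closed surface, so the problem can be written as
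\[
V=h+K\big(\la V-\curl((G-\mathrm{Id})V)\big)\,.
\]
On the space of divergence-free $H^4$ fields tangent to the boundary, the linear operator on the right has norm at most $C(|\la|+\|G-\mathrm{Id}\|_{C^4})$ and depends continuously on $(\Psi,\la)$. A Neumann series gives existence, uniqueness and continuity in $H^4\subset C^2$. The solution is smooth because $u=\cP u+\la Ku$, now with the operators of the domain $\Psi(\Om)$.
\end{proof}

In a solid torus the harmonic part can be replaced by the flux.

\begin{corollary}\label{C.Beltrami}
Let $M$ be the manifold associated with a profile based at a disk $D$. Consider the pairs $(E,\la)$, where $E:M\to\RR^3$ is a smooth embedding and $\la\in\RR$, with the topology of $C^5\times\RR$. There is an open set $\cO$ containing all the pairs $(E,0)$ such that, for $(E,\la)\in\cO$, there is a unique smooth solution $u(E,\la)$ of~\eqref{Beltrami} in $E(M)$ that is tangent to the boundary and has unit flux through $E(D)$. The field $E^*u(E,\la)\in C^2(M)$ is continuous on $\cO$.
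\end{corollary}

\begin{proof}
The harmonic fields of $E(M)$ are the multiples of a single field $h$. After cutting along $E(D)$, $h$ is the gradient of a function with a constant jump $c$ across the cut, and $c\neq0$ because $h\neq0$. If $V$ is divergence-free and tangent to the boundary, $\int V\cdot h\,dx$ is $c$ times the flux of $V$ through $E(D)$. Thus prescribing $\cP V$ amounts to prescribing the flux. In Proposition~\ref{P.Beltrami} the fields $u$ and $V$ have the same flux, so the claim holds near each pair $(E,0)$. The local solutions agree by uniqueness.
\end{proof}

\section{Approximation of area-preserving isotopies}
\label{S.approx}

For a function $H$ on $\RR^2$ we write $X_H:=(\pd_2H,-\pd_1H)$. An {\em admissible isotopy}\/ of $D$ is the flow $\vp_s$, $0\leq s\leq\ell$, of a smooth, compactly supported Hamiltonian $H_s$ that vanishes for $s$ near $0$ and $\ell$, and such that $\cR\vp_\ell(D)=D$.

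\begin{theorem}\label{T.approx}
Let $\vp_s$ be an admissible isotopy of $D$ and let $\de>0$. There is a profile $D_s=\Theta_s(D)$, with $\Theta_s=\vp_s$ for $s$ near $0$ and $\ell$, whose transport satisfies
\[
\sup_{0\leq s\leq\ell}\|\Phi_s-\vp_s\|_{C^2(D)}<\de\,.
\]
If the isotopy depends smoothly on $m$, so does $\Theta_s$, and the estimate holds for all $m$.
\end{theorem}

The proof rests on the following lemma. Fix $a>0$ such that $H_s=0$ for $s\notin[3a,\ell-3a]$.

\begin{lemma}\label{L.approx}
For any $k$ and $\de'>0$ there is a smooth $s$-dependent field, which for each $s$ is the gradient of a harmonic polynomial and vanishes for $s\notin[2a,\ell-2a]$, whose flow $\tilde\vp_s$ is defined on $D$ for $0\leq s\leq\ell$ and satisfies $\sup_s\|\tilde\vp_s-\vp_s\|_{C^k(D)}<\de'$. The field can be chosen to depend smoothly on $m$.
\end{lemma}

\begin{proof}
Take a disk that contains all the sets $\vp_s(D)$ in its interior. By convolution in $y$ with polynomial kernels, we approximate $H_s$ in the $C^{k+2}$ norm on this disk by a polynomial in $y$. Its coefficients are smooth in $(s,m)$ and vanish for $s\notin[3a,\ell-3a]$. Call $F_s$ its Hamiltonian field. It is enough to approximate the flow of $F_s$.

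With $z:=y_1+iy_2$, the Poisson bracket of two powers is
\[
\{z^j,\bar z^l\}=-2i\,jl\,z^{j-1}\bar z^{l-1}\,.
\]
Taking real and imaginary parts, we see that every real polynomial is a linear combination of Poisson brackets of real harmonic polynomials. If $H$ is harmonic, $X_H$ is the gradient of a harmonic function. Therefore
\[
F_s=\sum_{j=1}^Jc_j(s)\,[Y_j,Z_j]\,,\qquad[Y,Z]:=DZ\,Y-DY\,Z\,,
\]
where $Y_j,Z_j$ are fixed gradients of harmonic polynomials and the $c_j$ are smooth in $(s,m)$ and supported in $[3a,\ell-3a]$.

Let $\zeta(s)$ be a cutoff supported in $[2a,\ell-2a]$ and equal to $1$ on $[3a,\ell-3a]$. For $\te\in\RR/2\pi\ZZ$, set
\begin{align*}
X(s,\te,y)&:=\sum_{j=1}^J\sqrt{2j}\,\big(c_j(s)\cos j\te\;Y_j(y)+\zeta(s)\sin j\te\;Z_j(y)\big)\,,\\
X_1(s,\te,y)&:=\sum_{j=1}^J\sqrt{2/j}\,\big(c_j(s)\sin j\te\;Y_j(y)-\zeta(s)\cos j\te\;Z_j(y)\big)\,.
\end{align*}
Then $\pd_\te X_1=X$, and the average of $DX\,X_1$ in $\te$ is $F_s$. Hence there is a field $X_2$, periodic in $\te$ and with zero average, such that $\pd_\te X_2=DX\,X_1-F_s$.

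For small $\eta>0$, consider the equation
\begin{equation}\label{osc}
\frac{dy}{ds}=\frac1\eta\,X(s,s/\eta^2,y)\,,
\end{equation}
whose right hand side is of the required form. Make the change of variables
\[
y=\hat y+\eta X_1(s,s/\eta^2,\hat y)+\eta^2X_2(s,s/\eta^2,\hat y)\,.
\]
Equation~\eqref{osc} becomes
\[
(\mathrm{Id}+O(\eta))\frac{d\hat y}{ds}+\frac1\eta X+\pd_\te X_2+O(\eta)=\frac1\eta X+DX\,X_1+O(\eta)\,,
\]
that is, $d\hat y/ds=F_s(\hat y)+O(\eta)$. The errors are $O(\eta)$ together with all their derivatives in $\hat y$, uniformly in $(s,m)$ and on compact sets. The same holds for $y-\hat y$. By Gronwall's inequality, the flow of~\eqref{osc} is defined on $D$ for small $\eta$ and converges in $C^k(D)$ to that of $F_s$, uniformly in $(s,m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.approx}]
Apply the lemma with $k=6$. The domains $\tilde\vp_s(D)$ do not close up exactly, so we take a smooth function $\vartheta:[0,\ell]\to[0,1]$, equal to $0$ for $s\leq\ell-2a$ and to $1$ for $s\geq\ell-a$, and set
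\[
\Theta_s:=(1-\vartheta(s))\,\tilde\vp_s+\vartheta(s)\,\vp_s\,.
\]
For small $\de'$ these are embeddings of $D$. They coincide with $\vp_s$ near the endpoints, so they define a profile.

For $s\leq\ell-2a$, the domain $D_s$ is carried by the gradient of a harmonic function. Its area is constant and that function solves~\eqref{Neumann}, so $\Phi_s=\tilde\vp_s$.

For $s\geq\ell-2a$, neither $\vp_s$ nor $\tilde\vp_s$ depends on $s$. Hence
\[
\|\Theta_s-\vp_\ell\|_{C^6(D)}+\|\pd_s\Theta_s\|_{C^6(D)}\leq C\de'\,,
\]
with $C$ depending only on $\vartheta$. The Schauder estimates for~\eqref{Neumann} are uniform on domains $C^6$-close to $\vp_\ell(D)$, and give $\|\nabla_yq_s\|_{C^3(D_s)}\leq C\de'$. Therefore $\Phi_s$ is the composition of $\tilde\vp_\ell$ with a map within $C\de'$ of the identity in $C^2$. The theorem follows by taking $\de'$ small.
\end{proof}

\section{Two model maps and their perturbations}
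\label{S.model}

We now construct the maps to be approximated, following~\cite{Katok,BT}, and show that their hyperbolicity is stable.

\subsection{Construction of the models}

The symmetric matrix
\[
A:=\begin{pmatrix}13&8\\8&5\end{pmatrix}
\]
has eigenvalues $e^{\pm\si}$ with $\si>0$, and it is congruent to the identity modulo $4$. It acts on the quotient of the torus $\RR^2/\ZZ^2$ by $x\mapsto-x$. This quotient is a sphere with four cone points $c_0,\dots,c_3$, all of them fixed by $A$. Call $U$ their complement. The class $p\in U$ of $(\frac14,0)$ is a fixed point with eigenvalues $e^{\pm\si}$.

Take orthonormal linear coordinates in which $A(\xi_1,\xi_2)=(e^\si\xi_1,e^{-\si}\xi_2)$. The quadratic forms
\[
g:=d\xi_1^2+d\xi_2^2\,,\qquad Q:=d\xi_1^2-d\xi_2^2
\]
are well defined on $U$. Near each cone point we center these coordinates at it and write $\xi_1+i\xi_2=Re^{i\te/2}$, with $\te\in\RR/2\pi\ZZ$. Fix $R_0\in(0,1)$ so small that the four sets $\{R\leq e^{3\si}R_0\}$ are disjoint embedded cones that do not contain $p$.

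We will label each cone point either as a {\em hole}\/ or as a {\em slow point}. Let $\al$ be a smooth positive function on $U$ that equals $1$ except on the sets $\{R<R_0\}$ around the slow points. There we take it to be a nondecreasing function of $R$, equal to $R^{2/3}$ for small $R$. Near each cone point consider the field
\[
Z:=\si\al\,(\xi_1\pd_{\xi_1}-\xi_2\pd_{\xi_2})\,.
\]
Define $f_0$ as the time-one map of $Z$ on the sets $\{R<e^{2\si}R_0\}$, and as $A$ outside the sets $\{R\leq e^\si R_0\}$. The definitions agree on the overlap, since the trajectories starting there remain in $\{R>R_0\}$ up to time one. Thus $f_0$ is a diffeomorphism of $U$. It preserves the area form $\mu_0:=\al^{-1}d\xi_1\wedge d\xi_2$, because $Z$ is the Hamiltonian field of
\[
H:=\si\xi_1\xi_2=\tfrac12\si R^2\sin\te
\]
with respect to $\mu_0$. We next compactify $U$.

At a hole, set $I:=R^2/4$. Then $\mu_0=dI\wedge d\te$ and $H=2\si I\sin\te$. We attach a closed disk $\{-1\leq I\leq0\}$, with Cartesian coordinate $\sqrt{2(I+1)}\,e^{i\te}$ and area form $dI\wedge d\te$. We extend $H$ by the same formula, multiplied by a cutoff in $I$ that equals $1$ for $I\geq-\frac13$ and $0$ for $I\leq-\frac23$. The time-one map of this Hamiltonian is a smooth extension of $f_0$ that preserves the attached disk.

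At a slow point, set $w:=\frac{\sqrt3}2R^{2/3}e^{i\te}$ for small $R$. Then $\mu_0=dw_1\wedge dw_2$ and $H$ is a constant multiple of the cubic polynomial $|w|^2w_2$. We add the point $w=0$, which we still call $c_j$. The map $f_0$ extends smoothly, fixes this point and has derivative $\mathrm{Id}$ there.

The result is a smooth area-preserving diffeomorphism $f_0$ of a sphere. We always label $c_0$ as a hole. Removing the interior of its disk leaves a closed invariant disk $\DD$. By Moser's theorem for manifolds with boundary~\cite{DM}, we can identify $(\DD,\mu_0)$ with a round disk centered at the origin of $\RR^2$, with the standard area form. We consider two cases:
\begin{itemize}
\item In the {\em solid model}, $c_1,c_2,c_3$ are slow points and $D:=\DD$.
\item In the {\em perforated model}, $c_1,c_2,c_3$ are holes and $D$ is $\DD$ minus the interiors of their disks.
\end{itemize}
In both cases $f_0(D)=D$, and $U$ is the interior of $D$ minus the slow points.

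\subsection{Persistence of the cone field}

\begin{proposition}\label{P.cones}
For either model there is $\de_0>0$ with the following property. Let $f$ be a smooth diffeomorphism of $D$ with $\|f-f_0\|_{C^2(D)}<\de_0$. In the solid model, assume also that
\begin{equation}\label{jets}
f(c_j)=c_j\,,\qquad Df(c_j)=\mathrm{Id}\,,\qquad j=1,2,3\,.
\end{equation}
Then $f^*Q-Q$ is positive definite at every point of $U$.
\end{proposition}

\begin{proof}
We first check that, for some positive constants,
\begin{equation}\label{f0Q}
f_0^*Q-Q\geq c\,\al g\,,\qquad f_0^*(\al g)\leq C\al g\qquad\text{on }U\,.
\end{equation}
This is clear where $f_0=A$. Near a cone point, the Lie derivative of $Q$ is
\[
L_ZQ=2\si\big(\al g+R\,\al'(R)\,dR^2\big)\geq2\si\al g\,.
\]
As $R\al'$ is bounded, we also have $|L_Z(\al g)|\leq C\al g$. Integrating these inequalities along the flow of $Z$ gives~\eqref{f0Q}.

Set $k:=f\circ f_0^{-1}$, so that $\|k-\id\|_{C^2}\leq C\de_0$. We claim that
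\begin{equation}\label{kQ}
|k^*Q-Q|\leq C\de_0\,\al g\qquad\text{on }U\,.
\end{equation}
Together with~\eqref{f0Q}, this yields
\[
f^*Q-Q=f_0^*(k^*Q-Q)+(f_0^*Q-Q)\geq(c-C\de_0)\,\al g\,,
\]
which proves the proposition.

The claim is obvious on a fixed compact subset of $U$, so we can work near a cone point. With $t:=\log R$,
\[
Q=\operatorname{Re}\Big[e^{2t+i\te}\big(dt+\tfrac i2d\te\big)^2\Big]\,,\qquad g=e^{2t}\big(dt^2+\tfrac14d\te^2\big)\,.
\]
Hence it suffices to show that, in the coordinates $(t,\te)$, the difference $k-\id$ and its first derivatives are pointwise bounded by $C\de_0\al$.

At a hole $\al=1$. Since $k$ preserves the circle $\{I=0\}$, Taylor's formula gives
\[
k(I,\te)=\big(I\,k_1(I,\te),\ \te+k_2(I,\te)\big)\,,\qquad\|k_1-1\|_{C^1}+\|k_2\|_{C^1}\leq C\de_0\,.
\]
In the coordinates $(t,\te)$ we have $k-\id=(\frac12\log k_1,k_2)$ and $\pd_t=2I\pd_I$, so the bound holds.

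At a slow point, \eqref{jets} implies that $|k(w)-w|\leq C\de_0|w|^2$ and $|Dk(w)-\mathrm{Id}|\leq C\de_0|w|$. In complex notation, $k(w)=w\,(1+k_3(w))$ with
\[
|k_3|+|w|\,|Dk_3|\leq C\de_0|w|\,.
\]
So $\log k(w)-\log w$ and its derivatives with respect to the real and imaginary parts of $\log w$ are bounded by $C\de_0|w|$. This is the desired bound, because $\log w-\frac23t-i\te$ is constant and $|w|=\frac{\sqrt3}2\al$.
\end{proof}

\section{A criterion for the Bernoulli property}
\label{S.Bernoulli}

Let $f$ be a smooth diffeomorphism of a planar domain, with a fixed point $p$ whose eigenvalues are $\La_0>1$ and $\La_0^{-1}$. Let $e_+,e_-$ be corresponding unit eigenvectors. For a smooth function $r$ we set
\begin{equation}\label{defc}
\fc(f,r):=D^2r(e_+,e_-)+Dr\,(\mathrm{Id}-Df)^{-1}D^2f(e_+,e_-)\,,
\end{equation}
with all the derivatives evaluated at $p$. This number is defined up to a sign. It is linear in $r$ and vanishes on constants. If $p$ is replaced by its continuation when $f$ varies, the condition $\fc(f,r)\neq0$ is open in $C^2\times C^2$.

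\begin{theorem}\label{T.Bernoulli}
Let $f$ be a smooth diffeomorphism of $D$ that preserves a smooth area form $\mu$ of total mass one and each boundary circle. Let $U$ be the interior of $D$ minus finitely many fixed points, and let $r$ be a smooth positive function on $D$. Assume that:
\begin{enumerate}
\item[(a)] There is a smooth quadratic form $Q$ of signature $(1,1)$ on $U$ such that $f^*Q-Q$ is positive definite everywhere.
\item[(b)] There is a fixed point $p\in U$ as above at which $\fc(f,r)\neq0$.
\end{enumerate}
Then the special flow over $(f,\mu)$ with roof function $r$ is Bernoulli. Its Lyapunov exponents are almost everywhere $\chi,0,-\chi$ for some $\chi>0$, and its entropy is $\chi$.
\end{theorem}

The ergodicity of $f$ under hypothesis (a) is a case of the results of~\cite{Wojtkowski,KB}. We include the argument because its intermediate steps are needed for weak mixing.

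\subsection{Background from Pesin theory}

To apply results stated for closed manifolds, we extend $f$ to an area-preserving diffeomorphism of the sphere, as follows. Extend $\mu$ to an area form and $f$ to a diffeomorphism $\hat f$. On each disk of the complement of $D$, the form $\hat f^*\mu-\mu$ has zero integral and is flat at the boundary, so it has a primitive that is flat at the boundary. Moser's argument with this primitive corrects $\hat f$ without changing it on $D$. Extending $r$ too, the special flow becomes the restriction to an invariant set of a smooth volume-preserving flow without zeros on a closed $3$-manifold.

We use the following results of Pesin~\cite{Pesin}; see also~\cite{BP,OW}. The first two refer to an invariant set of a smooth area-preserving diffeomorphism of a closed surface on which the exponents are nonzero. They have counterparts for the unstable manifolds $W^u(x)$.
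\begin{enumerate}
\item[(P1)] For almost every $x$, the points whose forward orbit approaches that of $x$ exponentially fast form an injectively immersed $C^1$ line $W^s(x)$, depending measurably on $x$. On each compact arc of $W^s(x)$, the derivative of $f^n$ along the arc tends to zero exponentially and uniformly.
\item[(P2)] A set of full measure has full length in $W^s(x)$ for almost every $x$. Given a subset of zero length of a $C^1$ curve, the points $x$ for which $W^s(x)$ meets the curve transversally in that subset form a null set.
\item[(P3)] Consider a smooth volume-preserving flow on a closed $3$-manifold and an ergodic component of positive volume with exponents $\chi,0,-\chi$, where $\chi>0$. The entropy of the flow on this component is $\chi$. If the flow is weakly mixing there, then it is Bernoulli.
\end{enumerate}

\subsection{Ergodicity of the map}

\begin{lemma}\label{L.box}
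Under hypothesis {\rm(a)}, the exponents of $f$ are nonzero almost everywhere. Moreover, every point of $U$ has arbitrarily small neighborhoods $S'\subset S$ such that, for almost every $x\in S'$, the manifolds $W^s(x)$ and $W^u(x)$ contain compact arcs $\Ga^s(x),\Ga^u(x)\subset S$ through $x$, and each arc $\Ga^s(x)$ meets each arc $\Ga^u(x')$ transversally.
\end{lemma}

\begin{proof}
Let $L\subset U$ be compact and let $v$ be a vector at $x\in L$ with $Q(v)>0$. The sequence $Q(Df^nv)$ is increasing, and it is multiplied by at least a fixed factor $1+c_L>1$ at each visit of the orbit to $L$. At these visits, $Q(Df^nv)\leq C_L|Df^nv|^2$. Almost every $x\in L$ visits $L$ with positive frequency, so its top exponent is positive. The other one is its opposite because $f$ preserves area.

Take a recurrent point $x\in U$ as in (P1). The forward orbit of any point of $W^s(x)$ enters a compact neighborhood of $x$ in $U$ infinitely often. Thus $W^s(x)\subset U$. Besides, if $v\neq0$ is tangent to $W^s(x)$, the strictly increasing sequence $Q(Df^nv)$ has a subsequence that tends to zero. The same reasoning applies to $f^{-1}$, and we obtain
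\begin{equation}\label{cones}
Q<f^*Q<0\quad\text{on }TW^s(x)\,,\qquad Q>(f^{-1})^*Q>0\quad\text{on }TW^u(x)\,.
\end{equation}

Measure lengths on $W^s(x)$ with $\sqrt{-Q}$, and let $l(x)\in(0,\infty]$ be the length of the shorter component of $W^s(x)\setminus\{x\}$. By~\eqref{cones}, $l\circ f\leq l$, with strict inequality where $l$ is finite. Since $f$ preserves a finite measure, $l\circ f=l$ almost everywhere. Hence both halves of $W^s(x)$ have infinite length for almost every $x$, and likewise for $W^u(x)$.

Now fix a point of $U$ and take affine coordinates $(a,b)$ centered at it in which $Q=da^2-db^2$ at that point. By (a) and continuity, there is $k<1$ such that, on every small square $S:=\{|a|,|b|\leq\rho\}$,
\[
\{f^*Q<0\}\subset\{|da|\leq k|db|\}\,,\qquad\{(f^{-1})^*Q>0\}\subset\{|db|\leq k|da|\}\,.
\]
Let $S'$ be the concentric square of half-side $(1-k)\rho/2$. Along an arc of $W^s(x)$ contained in $S$, the coordinate $b$ is monotone and the length is bounded. So, for almost every $x\in S'$, both halves of $W^s(x)$ reach $\pd S$. The resulting arc $\Ga^s(x)$ is the graph of a $k$-Lipschitz function $a(b)$ from $[-\rho,\rho]$ to $(-\rho,\rho)$. Similarly, $\Ga^u(x')$ is the graph of a $k$-Lipschitz function $b(a)$. Two such graphs meet by the contraction principle, and they are transverse since $k<1$.
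\end{proof}

\begin{proposition}\label{P.ergodic}
Under hypothesis {\rm(a)}, $f$ is ergodic.
\end{proposition}

\begin{proof}
This is Hopf's argument. Let $G$ be continuous and let $G^\pm$ be its forward and backward Birkhoff averages. They exist and coincide on a set $\Sigma$ of full measure, and they are constant along stable and unstable manifolds, respectively. By (P2) there is $x'\in S'\cap\Sigma$ such that $\Sigma$ has full length in $\Ga^u(x')$. Again by (P2), for almost every $x\in S'$ the point $z$ where $\Ga^s(x)$ meets $\Ga^u(x')$ belongs to $\Sigma$. Then $G^+(x)=G^+(z)=G^-(z)=G^-(x')$. So $G^+$ is almost everywhere constant on $S'$, and hence on the connected set $U$.
\end{proof}

\subsection{Weak mixing of the flow}

\begin{proposition}\label{P.mixing}
Under hypotheses {\rm(a)} and {\rm(b)}, the special flow is weakly mixing.
\end{proposition}

\begin{proof}
The flow is ergodic by Proposition~\ref{P.ergodic}. If it is not weakly mixing, there are a real $\om\neq0$ and a measurable function $F$ on $D$ with $|F|=1$ such that $F\circ f=e^{i\om r}F$ almost everywhere.

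We first regularize $F$ along the invariant manifolds. Write $r_n:=\sum_{j=0}^{n-1}r\circ f^j$ and $r_{-n}:=-r_n\circ f^{-n}$ for $n\geq0$. Take a continuous complex function $G$ with $\int G\bar F\,d\mu=1$, and set
\[
F^\pm:=\lim_{n\to\infty}\frac1n\sum_{j=0}^{n-1}e^{-i\om r_{\pm j}}\,G\circ f^{\pm j}
\]
wherever the limits exist. They satisfy $F^\pm\circ f=e^{i\om r}F^\pm$. The $j$th summand equals $F\cdot(G\bar F)\circ f^{\pm j}$ almost everywhere. By the ergodic theorem, there is an invariant set $\Sigma$ of full measure on which $F^+$ and $F^-$ exist, coincide and have modulus one. If $x\in\Sigma$ and $z\in W^s(x)$, then $F^+(z)$ exists and
\[
F^+(z)=F^+(x)\exp\Big(i\om\sum_{j\geq0}\big[r(f^jx)-r(f^jz)\big]\Big)\,.
\]
By (P1), for almost every $x$ the function $F^+$ is Lipschitz and has modulus one on compact arcs of $W^s(x)$. The same holds for $F^-$ on $W^u(x)$.

Next we use the smooth normal form for a hyperbolic fixed point of an area-preserving map~\cite{Sternberg,BLW}. It provides a smooth parametrization $\phi$ of a neighborhood of $p=\phi(0)$ in which, on a square centered at the origin,
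\[
f(x_1,x_2)=\big(\La(I)\,x_1,\ \La(I)^{-1}x_2\big)\,,\qquad I:=x_1x_2\,,
\]
where $\La$ is smooth and $\La(0)=\La_0$. In these coordinates we can write
\[
r=T+R_1(x_1)+R_2(x_2)+I\,R_3(x_1,x_2)\,,
\]
with $T$ constant, $R_j$ smooth and $R_1(0)=R_2(0)=0$. The normal form has no quadratic terms, so applying $\pd_1\pd_2$ to the conjugacy relation at the origin gives
\[
(\mathrm{Id}-Df)\,\pd_1\pd_2\phi=D^2f(\pd_1\phi,\pd_2\phi)\,.
\]
Therefore $c:=R_3(0)=\pd_1\pd_2(r\circ\phi)(0)$ is a nonzero multiple of~\eqref{defc}, and $c\neq0$.

Apply Lemma~\ref{L.box} at $p$, with $S$ inside this coordinate square. The axes are the local invariant manifolds of $p$. They satisfy~\eqref{cones} for the same reason as before, so they cross $S$ as graphs of the kind described in the proof of the lemma. Choose a typical arc $\Ga^u$ in which $\Sigma$ has full length. Applying (P2) to the countably many curves $f^n(\Ga^u)$, we can then choose a typical arc $\Ga^s$ whose intersections with them all lie in $\Sigma$; these intersections are transverse by~\eqref{cones}. As the invariant manifolds of $p$ have measure zero, we can assume that neither arc contains $p$. So $\Ga^u$ crosses the stable axis transversally at a point $(0,b_0)$, and $\Ga^s$ crosses the unstable axis transversally at a point $(a_0,0)$, with $a_0b_0\neq0$.

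Near these points the arcs can be parametrized by $I$, as
\[
\Ga^u:\ \big(I/b(I),\,b(I)\big)\,,\qquad\Ga^s:\ \big(a(I),\,I/a(I)\big)\,,
\]
where $a,b$ are $C^1$, $a(0)=a_0$ and $b(0)=b_0$. The $n$th iterate of the normal form takes the first point to the second one if and only if
\[
\La(I)^nI=a(I)\,b(I)\,.
\]
For $I=t\La_0^{-n}$, the two sides tend to $t$ and $a_0b_0$, uniformly for bounded $t$. By the intermediate value theorem, for large $n$ there is a solution
\[
I_n=a_0b_0\La_0^{-n}(1+o(1))\,.
\]
Call $z_n\in\Ga^u$ the corresponding point. Its first $n$ iterates
\[
f^jz_n=\big(\La(I_n)^{j-n}a(I_n),\ \La(I_n)^{-j}b(I_n)\big)
\]
remain in the coordinate square, and $f^nz_n\in\Ga^s\cap\Sigma$.

Let us compute $r_n(z_n)$. The series $\sum_{j\geq1}R_1(\La^{-j}a)$ and $\sum_{j\geq0}R_2(\La^{-j}b)$ are Lipschitz functions of $(\La,a,b)$ near $(\La_0,a_0,b_0)$, and their tails beyond the $n$th term are $O(\La^{-n})$. Moreover, $\sum_{j<n}R_3(f^jz_n)=nc+O(1)$. Hence, for some constant $T'$,
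\begin{equation}\label{rn}
r_n(z_n)=nT+T'+c\,nI_n+O(\La_0^{-n})\,.
\end{equation}
On the other hand, since $f^nz_n\in\Sigma$,
\[
e^{i\om r_n(z_n)}=\frac{F^+(f^nz_n)}{F^-(z_n)}=\frac{F^+(a_0,0)}{F^-(0,b_0)}\,\big(1+O(\La_0^{-n})\big)\,,
\]
where we have used the Lipschitz bounds on $\Ga^s$ and $\Ga^u$. Combining this with~\eqref{rn}, we find real numbers
\[
\tau_n=c\,a_0b_0\,n\La_0^{-n}(1+o(1))
\]
such that $e^{i\om(nT+\tau_n)}$ is independent of $n$ for large $n$. Then $\om(T+\tau_{n+1}-\tau_n)$ is a convergent sequence in $2\pi\ZZ$, so it is eventually equal to its limit $\om T$. Thus $\tau_n$ is eventually constant. This is impossible, because $\tau_n$ tends to zero and is nonzero for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Bernoulli}]
By Lemma~\ref{L.box} and Proposition~\ref{P.ergodic}, the exponents of $f$ are almost everywhere $\pm\chi_f$, with $\chi_f>0$ constant. The special flow is then ergodic with exponents $\chi,0,-\chi$, where $\chi=\chi_f/\int r\,d\mu$. The rest follows from Proposition~\ref{P.mixing} and (P3).
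\end{proof}

\section{Proof of the main theorems}
\label{S.main}

Consider either of the two models. Take $\de_0$ as in Proposition~\ref{P.cones}, and so small that any diffeomorphism $f$ of $D$ with $\|f-f_0\|_{C^2}<\de_0$ preserves the orientation and each boundary circle, and has a hyperbolic fixed point in $U$, with positive eigenvalues, that continues $p$. Among the pairs formed by a smooth diffeomorphism $f$ of $D$ preserving some smooth area form and a smooth function $r$, the set
\[
\cG:=\big\{(f,r):\ \|f-f_0\|_{C^2(D)}<\de_0\,,\ \fc(f,r)\neq0\big\}
\]
is open in $C^2\times C^2$. It is invariant under adding a constant to $r$ and under multiplying $r$ by a nonzero constant.

Let $X$ be a smooth field on the manifold $M$ of a profile, tangent to the boundary, with $X^s>0$ and preserving a smooth volume form. Proposition~\ref{P.cones} and Theorem~\ref{T.Bernoulli} show that $X$ has the properties (i) and (ii) of Theorem~\ref{T.main} provided that
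\begin{equation}\label{goal}
(\Pi_X,r_X)\in\cG\quad\text{and, in the solid model, $\Pi_X$ satisfies~\eqref{jets}.}
\end{equation}

In view of~\eqref{varrho}, for an admissible isotopy we write
\[
\varrho[\vp](y):=-2|D|\int_0^\ell\ka(s)\cdot\vp_s(y)\,ds\,.
\]

\begin{lemma}\label{L.isotopy}
There is an admissible isotopy of $D$ with $\cR\vp_\ell=f_0$ on $D$ and $(f_0,\varrho[\vp])\in\cG$.
\end{lemma}

\begin{proof}
The map $F:=\cR^{-1}f_0$ is an area-preserving embedding of the round disk $\DD$. For $0\leq t\leq1$, the area-preserving embeddings
\[
y\mapsto tF(0)+t^{-1}\big(F(ty)-F(0)\big)
\]
form a smooth path from $DF(0)\in\mathrm{SL}(2,\RR)$ to $F$. As this group is connected, there is a smooth path $\vp_s^0$ of area-preserving embeddings of $\DD$ that equals the identity near $s=0$ and $F$ near $s=\ell$. Its velocity field is Hamiltonian on the disk $\vp_s^0(\DD)$. Extending the Hamiltonians with compact support, we get an admissible isotopy.

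Let $Y$ be a compactly supported Hamiltonian field with $Y(p)=0$ and $DY(p)=0$, and call $Y^t$ its flow. The vector $v:=D^2Y(p)(e_+,e_-)$ can be prescribed at will. Indeed, in linear coordinates centered at $p$ along $e_\pm$, the Hamiltonians $x_1x_2^2$ and $x_1^2x_2$ give nonzero multiples of $e_+$ and $e_-$. Since $\ka\not\equiv0$, we can choose $v$ and $\zeta\in C^\infty_c(0,\ell)$ so that
\[
d:=\int_0^\ell\zeta(s)\,\ka(s)\cdot D\vp_s^0(p)\,v\,ds\neq0\,.
\]
For $t\in\RR$, the isotopy $\vp_s:=\vp_s^0\circ Y^{t\zeta(s)}$ is admissible and has the same endpoint. It has the same $1$-jet at $p$ as $\vp_s^0$, and $D^2\vp_s=D^2\vp_s^0+t\zeta(s)D\vp_s^0\,D^2Y$ at $p$. Therefore
\[
\fc(f_0,\varrho[\vp])=\fc(f_0,\varrho[\vp^0])-2|D|\,d\,t\,,
\]
which is nonzero for all but one value of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.stable}]
Take the perforated model and the isotopy of Lemma~\ref{L.isotopy}. Theorem~\ref{T.approx} provides profiles whose transport converges to $\vp_s$ in $C^2(D)$, uniformly in $s$. In particular $|D_s|\to|D|$, so the function~\eqref{varrho} converges to $\varrho[\vp]$ in $C^2(D)$. We can thus fix a profile with $(\cR\Phi_\ell,\varrho)\in\cG$. By Theorem~\ref{T.harmonic}, we can then fix $\ep$ so small that $\cT_\ep$ lies in the interior of $\cU$ and has a harmonic field $h$ with $h^s>0$ and $(\Pi_h,r_h)\in\cG$. The tube has the required topology, since $f_0$ preserves each boundary circle of $D$.

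These conditions on $h$ are open in $C^2$. By Proposition~\ref{P.Beltrami}, they are satisfied by $\Psi^*u$ whenever the embedding $\Psi$ of $\cT_\ep$ is $C^5$-close to the identity and $|\la|$ is small. They also hold for the pullback of any field tangent to the boundary that is $C^2$-close to $u$. By~\eqref{goal}, all these fields satisfy (i) and (ii) if they are smooth and divergence-free.

Finally, approximating a defining function of $\cT_\ep$ by a polynomial, we obtain a domain $\Om_0$ with analytic boundary whose closure is the image of $\cT_\ep$ under a smooth embedding arbitrarily $C^5$-close to the identity. This domain has the properties in the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Take the solid model and the isotopy $\vp_s$ of Lemma~\ref{L.isotopy}. For a map $f=(f^1,f^2)$ of $D$, define
\[
J(f):=\big(f(c_j)-c_j,\ \pd_1f^1(c_j)-1,\ \pd_2f^1(c_j),\ \pd_1f^2(c_j)\big)_{j=1,2,3}\in\RR^{15}\,.
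\]
If $f$ preserves a smooth area form, its Jacobian is $1$ at every fixed point. In that case $J(f)=0$ is equivalent to~\eqref{jets}.

We embed $f_0$ in a family along which $J$ varies freely. For each $j$, multiply the five monomials of degree one or two in $y-c_j$ by a cutoff that equals $1$ near $c_j$, with the three supports disjoint and in the interior of $D$. Let $Y_m$ be the Hamiltonian field of the linear combination of these fifteen functions with coefficients $m\in\RR^{15}$. Call $Y_m^t$ its flow and set $f_m:=f_0\circ Y_m^1$. Since $Df_0(c_j)=\mathrm{Id}$,
\begin{align*}
f_m(c_j)&=c_j+Y_m(c_j)+O(|m|^2)\,,\\
Df_m(c_j)&=\mathrm{Id}+DY_m(c_j)+D^2f_0(c_j)\,Y_m(c_j)+O(|m|^2)\,.
\end{align*}
The map $m\mapsto(Y_m(c_j),DY_m(c_j))_j$ is an isomorphism onto $(\RR^2\times\mathfrak{sl}(2,\RR))^3$. Hence the derivative of $m\mapsto J(f_m)$ at zero is block triangular and invertible. After a smooth change of the parameter we can assume that
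\[
J(f_m)=m\qquad\text{for }|m|\leq\rho\,.
\]

Let $\vartheta$ be a smooth function equal to $0$ near $s=0$ and to $1$ near $s=\ell$. The isotopies $\vp_s^m:=\vp_s\circ Y_m^{\vartheta(s)}$ are admissible, with $\cR\vp_\ell^m=f_m$ and $\vp_s^m(D)=\vp_s(D)$. Reducing $\rho$, we have $(f_m,\varrho[\vp^m])\in\cG$ for $|m|\leq\rho$. From now on $\rho$ is fixed.

Apply Theorems~\ref{T.approx} and~\ref{T.harmonic} with the parameter $m$, as in the previous proof. We obtain a smooth family of profiles $\Theta_s^m(D)$ and a single $\ep>0$ such that, for $|m|\leq\rho$, the corresponding tube lies in the interior of $\cU$ and has a harmonic field $X$ with
\begin{equation}\label{open}
X^s>0\,,\qquad(\Pi_X,r_X)\in\cG\,,\qquad|J(\Pi_X)-m|<\rho\,.
\end{equation}
These conditions do not change if $X$ is multiplied by a positive constant, so we can assume that its flux is one.

Let $M$ be the manifold of the profile $\vp_s(D)$. The tubes are the images of the embeddings
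\[
E_m:M\to\RR^3\,,\qquad E_m(s,y):=x_\ep\big(s,\Theta_s^m\circ(\vp_s^m)^{-1}(y)\big)\,.
\]
They are well defined because $\Theta_s^m=\vp_s^m$ near $s=0$ and $s=\ell$. They preserve the coordinate $s$ and the parametrization of the section $D$. So, in the notation of Corollary~\ref{C.Beltrami}, the field $X=E_m^*u(E_m,0)$ satisfies~\eqref{open}.

By that corollary, the triples $(E,\la,m)$ such that $(E,\la)\in\cO$, $E(M)$ lies in the interior of $\cU$ and $E^*u(E,\la)$ satisfies~\eqref{open} form an open set. It contains the compact set $\{(E_m,0,m):|m|\leq\rho\}$. Hence there is $\de>0$ such that it contains every triple with $\|E-E_m\|_{C^5}<\de$ and $|\la|<\de$.

Identify $M$, through a diffeomorphism, with a solid torus of revolution in $\RR^3$. By the Weierstrass theorem there is a map $\tilde E_m(x)$, polynomial in $(m,x)$, such that $\tilde E_m$ is an embedding with $\|\tilde E_m-E_m\|_{C^5}<\de$ for all $|m|\leq\rho$. We take the approximation so close that the solid tori $\tilde E_m(M)$ are isotopic to the tubes $E_m(M)$. Their boundaries are analytic.

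Fix $|\la|<\de$ and set $X_m:=\tilde E_m^*u(\tilde E_m,\la)$. By~\eqref{open}, the continuous map
\[
m\mapsto m-J(\Pi_{X_m})
\]
sends the closed ball $\{|m|\leq\rho\}$ into itself. Brouwer's theorem gives a fixed point $m$, for which $J(\Pi_{X_m})=0$. Then $X_m$ satisfies~\eqref{goal}. So the Beltrami field $u:=u(\tilde E_m,\la)$ has the properties (i) and (ii) in the interior $\Om$ of $\tilde E_m(M)$, and it does not vanish because $X_m^s>0$.

It only remains to recall that a solution of~\eqref{Beltrami} that is tangent to an analytic boundary is analytic up to the boundary (see~\cite[Appendix~A]{ELP}, and~\cite{Morrey} for the harmonic case). Thus $u$ extends analytically to a neighborhood of $\overline\Om$, where it still solves~\eqref{Beltrami}.
\end{proof}

\section{A comment about nearby steady flows}
\label{S.remarks}

We finish by observing that Theorem~\ref{T.stable} yields a complete local description of the set of steady Euler flows in an open set of Euclidean domains. The reasoning is the one used in~\cite{EKP} on Riemannian manifolds.

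Let $\Om$ be any of the domains in that theorem and let $u$ be the field corresponding to $\la=0$. Suppose that $v$ is a smooth steady Euler flow in $\Om$, with pressure $P$, that is $C^2$-close to $u$. Then $v$ does not vanish and has a dense stream line, so its continuous first integrals are constant. Applying this first to $P+\frac12|v|^2$ and then to the ratio between $\curl v$ and $v$, we find that $\curl v=\la v$ for a small constant $\la$. In the notation of Section~\ref{S.Beltrami},
\[
v=(\mathrm{Id}-\la K)^{-1}h\,,\qquad h:=\cP v\,.
\]
Conversely, this formula gives a steady flow close to $u$ for every $(\la,h)\in\RR\times\cH$ close to $(0,u)$. As the first Betti number of $\Om$ is four, the smooth steady flows near $u$ form a five-parameter family. In the language of plasma physics, no smooth magnetohydrostatic equilibrium with nonconstant pressure is $C^2$-close to the vacuum field $u$.

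\end{document}
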